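\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem-intro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Almost balanced metrics and strong Bogomolov inequalities}
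\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on a simply connected projective manifold of dimension $n\geq 2$, the discriminant of a stable sheaf of rank $r\geq 2$ is at least a constant times $r^{n/(n-1)}$, and that this exponent is optimal. The proof rests on an estimate, uniform in the rank, for the Bergman kernel of a Hermite-Einstein metric at a fixed level. As a corollary, we prove the conjecture of Fu, Li and Zhao on the Le Potier function for all surfaces with finite fundamental group.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,H)$ be a polarized complex projective manifold of dimension $n\geq2$. Bogomolov's inequality \cite{Bo} says that the discriminant $\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2$ of a slope stable sheaf of rank $r$ satisfies $\Delta(E)\cdot H^{n-2}\geq0$. Guided by string theory, M.~Douglas, R.~Reinbacher and S.-T.~Yau \cite{DRY} conjectured that on simply connected surfaces with ample or trivial canonical bundle the discriminant is in fact bounded below by a multiple of $r^2$, as soon as $r\geq2$. They also proposed an analogue for Calabi-Yau threefolds. Their explicit bounds turned out to be too optimistic \cite{CM,Ja}, and T.~Nakashima \cite{Na} went on to study \emph{strong Bogomolov inequalities}
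\[
\Delta(E)\cdot H^{n-2}\geq \delta\, r^{\ell},
\]
where $\delta>0$ is only required to be independent of $E$. On a simply connected surface with $K_X\cdot H<0$ or $K_X$ trivial, the case $\ell=2$ follows from Serre duality and the Riemann-Roch formula, as in \cite{DL,Muk}. This argument breaks down when $K_X\cdot H>0$, since $H^2(X,\End E)$ is then out of control.

The same question arises for Bridgeland stability conditions. Let $\phi(\mu)$ be the supremum of $\ch_2(E)/(rH^2)$ over the semistable sheaves of slope $\mu$ on a surface. The upper semicontinuous regularization of $\phi$ is the \emph{Le Potier function}. L.~Fu, C.~Li and X.~Zhao \cite{FLZ} conjectured that it is discontinuous at $0$ whenever $H^1(X,\cO_X)=0$. H.~Dell \cite{De} found counterexamples with infinite fundamental group. To our knowledge, the simply connected case has remained open. Weaker bounds, of the form $\ch_2(E)\cdot H^{n-2}\leq-\delta\,|c_1(E)\cdot H^{n-1}|$ for sheaves of small slope, have been obtained on hypersurfaces and on several families of Calabi-Yau threefolds, where they are used to construct stability conditions \cite{Li,Kos,FKLR}.

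Our main estimate has an analogue in the theory of balanced metrics. Following S.~K.~Donaldson \cite{Do2} and X.~Wang \cite{Wa}, J.~Keller \cite{Ke} passes from Hermite-Einstein type equations to finite dimensional data by means of the Bergman kernel. The key point there is that a solution, twisted by a high power $L^k$ of the polarization and suitably corrected, is \emph{almost balanced}. In those works the bundle is fixed and the small parameter is $1/k$. We do the opposite: we fix the level, let the bundle and its rank vary, and use the discriminant as the small parameter. On a simply connected surface, the Bergman kernel of a Hermite-Einstein bundle is then close to a scalar, with an error that does not involve the rank (Theorem \ref{almost}). But the endomorphism bundle of a stable bundle is very far from balanced at level zero, and this forces the discriminant to be large.

\medskip
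In a first part, we attach an energy to a torsion free sheaf and control it under restriction to hyperplane sections. Then we prove the estimate on the Bergman kernel, which settles the case of surfaces. In the fourth section we lift sections from a surface to $X$, and we obtain (Theorems \ref{main} and \ref{sharp}):

\begin{theorem-intro}
Let $(X,H)$ be a polarized projective manifold of dimension $n\geq2$ whose fundamental group is finite, of order $m$. There exists $\delta>0$ such that every slope stable torsion free sheaf $E$ of rank $r>m$ satisfies
\[
\Delta(E)\cdot H^{n-2}\ \geq\ \delta\, r^{\frac{n}{n-1}}.
\]
There is no $(X,H)$ for which the exponent can be increased.
\end{theorem-intro}

As a corollary, the conjecture of Fu, Li and Zhao holds for all surfaces with finite fundamental group. Conversely, if the fundamental group is infinite and residually finite, then both the strong inequality and the drop of $\phi$ near $0$ fail (Theorem \ref{lepotier}). We also obtain the linear bound mentioned above on every projective manifold with finite fundamental group (Theorem \ref{linear}). Our constants depend on $(X,H)$ and are not explicit. We have nothing to say about infinite fundamental groups with only finitely many finite quotients.

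\section{Preliminaries}

\subsection{Notions of stability and energy}

All manifolds are connected. Replacing $H$ by a multiple only changes the constants in our statements, so we assume that $H$ is very ample. We put $d=H^n$ and $E(j)=E\otimes H^{j}$.

For $\xi\in \NS(X)_\R$, let $\mu(\xi)=\xi\cdot H^{n-1}/d$. For a torsion free sheaf $E$ of rank $r=r(E)$, let $\xi(E)=c_1(E)/r$ and $\mu(E)=\mu(\xi(E))$. Stability always refers to this slope, which we also use when $n=1$. The \emph{stable factors} of $E$ are the graded pieces of a filtration which refines the Harder-Narasimhan filtration and has stable torsion free quotients.

\begin{notation}
For $n\geq2$ we set
\[
\D(E)=\frac{\Delta(E)\cdot H^{n-2}}{r},\qquad |\xi|^2=2d\,\mu(\xi)^2-\xi^2\cdot H^{n-2}.
\]
\end{notation}

By the Hodge index theorem, $|\cdot|$ is a euclidean norm on $\NS(X)_\R$ and $|\xi|^2\geq d\,\mu(\xi)^2$. We shall use the following standard facts \cite{HL}. One has $\D(E)\geq0$ if $E$ is semistable. Twisting by a line bundle preserves $\D$. The sheaves $E^*$ and $E^{**}$ are stable (resp.\ semistable) if $E$ is, and $\D(E^*)=\D(E^{**})\leq\D(E)$.

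\begin{definition}
Let $E$ be torsion free with stable factors $G_i$ of ranks $r_i$, and let $\eta\in\NS(X)_\R$. Put $q_\eta(E)=\sum_i r_i\,(\mu(G_i)-\mu(\eta))^2$. If $n\geq2$, the \emph{energy} of $E$ relative to $\eta$ is
\[
e_\eta(E)=d\,q_\eta(E)-\ch_2^\eta(E)\cdot H^{n-2},\qquad \ch_2^\eta=\ch_2-\eta\, c_1+\tfrac r2\eta^2 .
\]
We omit $\eta$ when $\eta=0$.
\end{definition}

Since $\ch_2^\eta$ is additive and equals $\frac r2(\xi-\eta)^2-\frac{\Delta}{2r}$, we have
\begin{equation}\label{energy}
e_\eta(E)=\sum_i e_\eta(G_i)=\frac12\sum_i\Big(\D(G_i)+r_i\,|\xi(G_i)-\eta|^2\Big).
\end{equation}
In particular
\begin{equation}\label{energy2}
d\,q_\eta(E)\leq 2e_\eta(E),\qquad |\ch_2^\eta(E)\cdot H^{n-2}|\leq e_\eta(E).
\end{equation}

\subsection{Restriction to hyperplane sections}

The degree $d$ and the slope do not change under restriction to a smooth $Y\in|H|$, and neither does $|\cdot|$ when $n\geq3$. We need the following result of A.~Langer \cite[Theorem 3.1]{La}, stated in characteristic zero and with our normalization of slopes.

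\begin{theorem}[Langer]\label{langer}
Let $n\geq2$, let $G$ be a semistable torsion free sheaf and let $Y\in|H|$ be general. If $\rho_l$ and $\mu_l$ are the ranks and slopes of the Harder-Narasimhan factors of $G|_Y$, then
\[
d\sum_{l<l'}\rho_l\rho_{l'}(\mu_l-\mu_{l'})^2\leq\Delta(G)\cdot H^{n-2}.
\]
Equivalently, $d\sum_l\rho_l(\mu_l-\mu(G))^2\leq\D(G)$.
\end{theorem}

\begin{lemma}\label{restrict}
Let $E$ be torsion free and $Y\in|H|$ general. For all $\eta$, we have $d\,q_\eta(E|_Y)\leq2e_\eta(E)$. If $n\geq3$, we also have $e_\eta(E|_Y)\leq3e_\eta(E)$.
\end{lemma}

\begin{proof}
For a stable factor $G_i$ of $E$, Theorem \ref{langer} and (\ref{energy}) give
\[
d\,q_\eta(G_i|_Y)\leq\D(G_i)+d\,r_i(\mu(G_i)-\mu(\eta))^2\leq2e_\eta(G_i).
\]
The sheaf $E|_Y$ is an iterated extension of the torsion free sheaves $G_i|_Y$. So its Harder-Narasimhan polygon lies below that of $\bigoplus G_i|_Y$, with the same endpoints. By convexity of $t\mapsto(t-\mu(\eta))^2$ we get $q_\eta(E|_Y)\leq\sum_i q_\eta(G_i|_Y)$ (see \cite[Section 12]{AB}). This is the first inequality. The second follows from it and (\ref{energy2}), because $\ch_2^\eta(E|_Y)\cdot H^{n-3}=\ch_2^\eta(E)\cdot H^{n-2}$.
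\end{proof}

\begin{remark}\label{flag}
To prove an inequality with a constant depending only on $(X,H)$, it suffices to prove it for each countable family of sheaves, with a constant depending on the family. Indeed, if there were no uniform constant, the best constant would tend to infinity along a sequence of sheaves.

Given a countable family of reflexive sheaves, we can choose successive very general smooth hyperplane sections $X=X_n\supset X_{n-1}\supset\dots\supset X_2=S$. For every member $E$ of the family, the restrictions $E|_{X_k}$ are then reflexive \cite[Section 1.1]{HL}, and
\begin{equation}\label{flagenergy}
e_\eta(E|_S)\leq3^{n-2}e_\eta(E)\qquad\text{for all }\eta\in\NS(X)_\R .
\end{equation}
We may therefore let our constants depend on this flag. Note that $E|_S$ is locally free, and that $S$ is simply connected if $X$ is, by the Lefschetz theorem.
\end{remark}

\section{Hermite-Einstein metrics and almost balanced metrics}

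In this part, $(S,\omega)$ is a simply connected compact K\"ahler surface and $dV=\omega^2/2$. For linear maps between hermitian spaces, $|\cdot|$ is the Hilbert-Schmidt norm, \emph{not} divided by the dimension, and $|\cdot|_{op}$ is the operator norm. We use constantly that $|AB|\leq|A|_{op}|B|$ and $|AB|\leq|A|\,|B|_{op}$.

\subsection{The Bergman kernel at a fixed level}

\begin{definition}
Let $W$ be a hermitian holomorphic bundle on $S$. Equip $H^0(S,W)$ with the $L^2$ metric, and let $\ev_x:H^0(S,W)\to W_x$ be the evaluation map. The \emph{Bergman kernel} of $W$ is $\B_W(x)=\ev_x\ev_x^*\in\End(W_x)$. As in \cite{Wa,Ke}, the metric is \emph{balanced} if $\B_W$ is a constant multiple of the identity.
\end{definition}

We fix a hermitian holomorphic line bundle $L$. Let $W$ be a hermitian holomorphic bundle of rank $R$ whose Chern curvature $F$ satisfies
\begin{equation}\label{HE}
\Lambda_\omega F=0,\qquad c_1(W)=0 .
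\end{equation}
Then $F$ is anti-self-dual, and the Chern-Weil formula reads
\begin{equation}\label{CW}
\varepsilon^2:=\int_S|F|^2\,dV=-8\pi^2\,\ch_2(W).
\end{equation}
In this part, $C$ denotes constants that depend on $(S,\omega)$ and $L$, but not on $W$ or $R$.

\begin{theorem}\label{almost}
For every $W$ satisfying (\ref{HE}), we have
\begin{equation}\label{upper}
h^0(S,W\otimes L)\leq R\,h^0(S,L)+C\varepsilon^2 .
\end{equation}
If moreover $H^1(S,L)=0$, then
\begin{equation}\label{kernel}
\int_S\big|\B_{W\otimes L}-\B_L\,\Id_W\big|^2dV\leq C\varepsilon^2 .
\end{equation}
\end{theorem}

In particular, if $L$ is balanced and $H^1(S,L)=0$, then $W\otimes L$ is balanced up to an error controlled by $\ch_2(W)$ alone.

\begin{proof}
Put $V=H^0(S,W\otimes L)$ and $V_0=\C^R\otimes H^0(S,L)$, of dimensions $N$ and $N_0$. Let $\ev$ and $\ev^0$ be the evaluation maps of $W\otimes L$ and $\C^R\otimes L$. Then $\int_S|\ev|^2dV=N$ and $\ev^0(\ev^0)^*=\B_L\Id$.

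\smallskip
\emph{Step 1: pointwise bound.} Let $s\in V$. Since $\Lambda_\omega F=0$, the Bochner formula gives $\sqrt{-1}\Lambda_\omega\partial\bar\partial|s|^2\geq-\kappa|s|^2$, where $\kappa$ depends only on the curvature of $L$. The mean value inequality for non negative subsolutions of this scalar equation yields $\sup|s|^2\leq C\int_S|s|^2dV$. The same applies to $V_0$. Hence
\begin{equation}\label{op}
|\ev_x|_{op}\leq C,\qquad|\ev^0_x|_{op}\leq C\qquad\text{for all }x\in S.
\end{equation}

\emph{Step 2: comparison with the trivial bundle.} By Lemma \ref{frame}, there is a smooth section $U$ of $\Hom(\C^R,W)$ such that $P=\Id-UU^*$ satisfies $0\leq P\leq\Id$ and
\begin{equation}\label{UP}
\int_S\big(|\nabla U|^2+\tr P\big)dV\leq C\varepsilon^2 .
\end{equation}
Consider the smooth section $U^*\ev$ of $\Hom(V,\C^R)\otimes L$. As $\ev$ is holomorphic, (\ref{op}) gives $|\bar\partial(U^*\ev)|\leq C|\nabla U|$. The $L^2$ projection of $U^*\ev$ on the holomorphic sections has the form $\ev^0T$. Here $T:V\to V_0$ is the map $s\mapsto U^*s$ followed by an orthogonal projection, so $|T|_{op}\leq1$. We apply to each matrix entry the spectral gap of $\bar\partial^*\bar\partial$ on the fixed line bundle $L$. This gives
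\begin{equation}\label{close}
\int_S|U^*\ev-\ev^0T|^2dV\leq C\varepsilon^2 .
\end{equation}
On the other hand $|\ev|^2-|U^*\ev|^2=\tr(P\,\B_{W\otimes L})\leq C\,\tr P$, by (\ref{op}). Using (\ref{UP}), (\ref{close}) and Pythagoras' theorem, we obtain
\begin{equation}\label{NT}
N\leq\int_S|U^*\ev|^2dV+C\varepsilon^2\leq|T|^2+C\varepsilon^2 .
\end{equation}
Since $T$ is a contraction with values in $V_0$, we have $|T|^2\leq N_0$. This proves (\ref{upper}).

\smallskip
\emph{Step 3: the lower bound on $N$.} Assume now that $H^1(S,L)=0$. The dual bundle $W^*$ satisfies (\ref{HE}) with the same $\varepsilon$. By Serre duality and (\ref{upper}) for the line bundle $K_S\otimes L^{-1}$,
\[
h^2(S,W\otimes L)\leq R\,h^2(S,L)+C\varepsilon^2 .
\]
The Riemann-Roch formula and (\ref{CW}) give $\chi(W\otimes L)=R\chi(L)-\varepsilon^2/8\pi^2$. Therefore
\[
N\geq\chi(W\otimes L)-h^2(S,W\otimes L)\geq N_0-C\varepsilon^2 .
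\]
As $0\leq\Id-TT^*\leq\Id$, we deduce from (\ref{NT}) that
\begin{equation}\label{TT}
|\Id-TT^*|^2\leq\tr(\Id-TT^*)=N_0-|T|^2\leq C\varepsilon^2 .
\end{equation}

\emph{Step 4: the kernels.} Put $A=U\ev^0T$. Then $\ev-A=P\,\ev+U(U^*\ev-\ev^0T)$. Since $|P|^2\leq\tr P$, it follows from (\ref{op}), (\ref{UP}) and (\ref{close}) that $\int_S|\ev-A|^2dV\leq C\varepsilon^2$. Both $\ev$ and $A$ are bounded in operator norm, so
\[
\int_S|\B_{W\otimes L}-AA^*|^2dV\leq C\varepsilon^2 .
\]
Finally,
\[
\B_L\Id_W-AA^*=\B_LP+U\ev^0(\Id-TT^*)(\ev^0)^*U^* .
\]
The right hand side has $L^2$ norm at most $C\varepsilon$, by (\ref{op}), (\ref{UP}) and (\ref{TT}). This proves (\ref{kernel}).
\end{proof}

\subsection{The strong inequality on surfaces}

\begin{theorem}\label{surface}
Let $(S,H)$ be a simply connected polarized surface. There exists $\delta>0$ such that $\D(E)\geq\delta\,r$ for every stable torsion free sheaf $E$ of rank $r\geq2$.
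\end{theorem}

\begin{proof}
Passing to $E^{**}$, we can assume that $E$ is locally free. Fix a K\"ahler form $\omega\in c_1(H)$, of volume $v$. By the theorem of Donaldson and Uhlenbeck-Yau \cite{Do1,UY}, the stable bundle $E$ has a Hermite-Einstein metric. The induced metric on $W=\End E$ satisfies (\ref{HE}), and $\ch_2(W)=-\Delta(E)$.

We apply (\ref{kernel}) to the trivial hermitian line bundle $L=\cO_S$, for which $H^1(S,L)=0$ and $\B_L=1/v$. A stable bundle is simple, so $\B_W$ is $1/v$ times the orthogonal projection of $\End E_x$ on the line $\C\,\Id$. Thus (\ref{kernel}) becomes
\[
\frac{r^2-1}{v}\leq 8\pi^2C\,\Delta(E).\qedhere
\]
\end{proof}

\section{The strong inequality in any dimension}

\subsection{Cohomological estimates on a surface}

Let $(S,H)$ be a simply connected polarized surface. Here the constants $C$ depend only on $(S,H)$.

\begin{lemma}\label{curve}
Let $G$ be torsion free on $S$ and let $Z\in|H|$ be general. Then
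\[
\sum_{j\geq1}h^0(Z,G(-j))\leq4e(G),\qquad H^0(Z,G(-j))=0\quad\text{for }j>\sqrt{2e(G)}.
\]
Moreover, for each $k\geq0$ there is a constant $C_k$ such that $h^0(S,G(k))\leq C_k(r(G)+e(G))$.
\end{lemma}

\begin{proof}
A semistable bundle of rank $\rho$ and slope $\mu$ on $Z$ has no sections if $\mu<0$, and at most $\rho(d\mu+1)$ independent sections otherwise. Let $\rho_l,\mu_l$ be the ranks and slopes of the Harder-Narasimhan factors of $G|_Z$. By Lemma \ref{restrict}, $\sum\rho_l\mu_l^2\leq2e(G)/d$. This gives the vanishing, as well as
\[
\sum_{j\geq1}h^0(Z,G(-j))\leq\sum_{\mu_l\geq1}\rho_l\,\mu_l(d\mu_l+1)\leq(d+1)\sum_l\rho_l\mu_l^2\leq4e(G).
\]
Similarly, $h^0(Z,G(i))\leq C_k(r(G)+e(G))$ for $0\leq i\leq k$. The last assertion follows because $h^0(S,G(k))\leq\sum_{i\leq k}h^0(Z,G(i))$.
\end{proof}

\begin{lemma}\label{factor}
Let $G$ be a stable torsion free sheaf on $S$ which is not isomorphic to $\cO_S$. Then $r(G)\leq Ce(G)$, and $h^i(S,G(-j))\leq Ce(G)$ for all $i$ and for $j\in\{0,1\}$.
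\end{lemma}

\begin{proof}
If $r(G)\geq2$, the first assertion is Theorem \ref{surface} combined with (\ref{energy}). If $r(G)=1$, then $G=M\otimes I$, where $M$ is a line bundle and $I$ is an ideal sheaf of finite colength $\ell$, and $e(G)=\ell+\frac12|c_1(M)|^2$. Since $S$ is simply connected, $c_1$ identifies $\mathrm{Pic}(S)$ with a lattice in $\NS(S)_\R$. So $e(G)$ is bounded away from zero.

It remains to bound the cohomology by $C(r(G)+e(G))$. For $h^0$, this is Lemma \ref{curve}. Choose $k\geq 0$ such that $(k-1)H-K_S$ is effective. Then $h^2(G(-j))=h^0(G^*\otimes K_S(j))\leq h^0(G^*(k))$. As $e(G^*)\leq e(G)$, the same lemma bounds $h^2$. Finally, the Riemann-Roch formula, (\ref{energy}) and (\ref{energy2}) give
\[
|\chi(G(-j))|\leq C\big(r(G)+r(G)|\xi(G)|+|\ch_2(G)|\big)\leq C(r(G)+e(G)),
\]
and this bounds $h^1$.
\end{proof}

\begin{proposition}\label{cohom}
Let $E$ be a vector bundle of rank $r$ on $S$, and put $e=e(E)$. Then:
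\begin{enumerate}
\item $r|\mu(E)|\leq Ce$;
\item $h^0(S,E)\geq r-Ce$;
\item $h^1(S,E(-j))\leq Ce$ for all $j\geq1$, and $H^1(S,E(-j))=0$ for $j\geq C(1+e)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_i$ be the stable factors of $E$. By Lemma \ref{factor} and (\ref{energy}), those which are not isomorphic to $\cO_S$ have total rank at most $Ce$. Each of them satisfies $2r_i|\mu(G_i)|\leq r_i+r_i\mu(G_i)^2\leq Ce(G_i)$, which gives the first point. For the second, we write
\[
h^0(E)\geq\chi(E)-h^2(E)\geq\sum_i\big(\chi(G_i)-h^2(G_i)\big)=\sum_i\big(h^0(G_i)-h^1(G_i)\big).
\]
A trivial factor contributes $1$ to the last sum. Any other factor contributes at least $-Ce(G_i)$.

For the third point, put $M_j=H^1(S,E(-j))$. Since $H^1(S,\cO_S(-1))=0$, Lemma \ref{factor} gives $\dim M_1\leq Ce$. Let $Z=\{x=0\}\in|H|$ be general. We have exact sequences
\[
H^0(Z,E(-j))\longrightarrow M_{j+1}\stackrel{x}{\longrightarrow}M_j\longrightarrow H^1(Z,E(-j)).
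\]
With Lemma \ref{curve}, they show that $\dim M_j\leq Ce$ for all $j\geq1$.

The vanishing is proved by Mumford's argument \cite[Lecture 14]{Mum}. Let $j_0=\lfloor\sqrt{2e}\rfloor+2$. For $j\geq j_0$ we have $H^0(Z,E(1-j))=H^0(Z,E(-j))=0$, so $x:M_{j+1}\to M_j$ is injective. Suppose that it is bijective for some $j\geq j_0$, and let $u\in M_{j+1}$. Choose $y_1,y_2\in H^0(S,H)$ with no common zero on $Z$. The classes $y_1u$ and $y_2u$ lie in $M_j=xM_{j+1}$, so they restrict to zero on $Z$. The Koszul sequence
\[
0\to E(-j-1)|_Z\to E(-j)|_Z^{\oplus2}\to E(1-j)|_Z\to0
\]
shows that $(y_1,y_2)$ is injective on $H^1(Z,E(-j-1))$. Hence $u|_Z=0$, that is $u\in xM_{j+2}$. Thus the next map is bijective too, and by induction so are all the following ones. Since $E$ is locally free, $M_i=0$ for large $i$, and we conclude that $M_j=0$.

Therefore, from $j_0$ on, $\dim M_j$ decreases strictly until it reaches zero. It vanishes for $j\geq j_0+\dim M_{j_0}$.
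\end{proof}

\subsection{Construction of sections}

In this subsection $X$ is simply connected, of dimension $n\geq2$. The constants in the statements depend only on $(X,H)$. In the proofs we work with a flag as in Remark \ref{flag}.

\begin{proposition}\label{sections}
Every reflexive sheaf $E$ of rank $r$ on $X$, with energy $e=e(E)$, satisfies
\[
r|\mu(E)|\leq Ce,\qquad h^0(X,E)\geq r-Ce(1+e)^{n-2}.
\]
\end{proposition}

\begin{proof}
By (\ref{flagenergy}), the conclusions of Proposition \ref{cohom} hold for $E|_S$ with $e=e(E)$. This gives the first inequality. It also gives an integer $J\leq C(1+e)$ for which the following statement is true when $k=2$:
\begin{equation}\label{induction}
h^1(X_k,E(-j))\leq Ce(1+e)^{k-2}\ \text{ for }j\geq1,\qquad H^1(X_k,E(-j))=0\ \text{ for }j\geq J.
\end{equation}
Assume (\ref{induction}) for some $k<n$. The sheaf $E|_{X_{k+1}}$ is reflexive, so it has depth at least two at every closed point. By the lemma of Enriques-Severi-Zariski, $H^1(X_{k+1},E(-j))=0$ for large $j$. The restriction sequences then give
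\[
h^1(X_{k+1},E(-j))\leq\sum_{i\geq j}h^1(X_k,E(-i)).
\]
This sum has at most $J$ non zero terms, and none if $j\geq J$. So (\ref{induction}) holds for all $k\leq n$. Using the restriction sequences once more, we obtain
\[
h^0(X,E)\geq h^0(S,E)-\sum_{k=3}^nh^1(X_k,E(-1))\geq r-Ce(1+e)^{n-2}.\qedhere
\]
\end{proof}

The energy also involves $c_1(E)$. The next lemma shows that this contribution can be removed by a twist.

\begin{lemma}\label{twist}
There exist $c,C>0$ with the following property. If $E$ is a stable reflexive sheaf of rank $r$ with $\D(E)\leq c\,r$, then there is a line bundle $L$ on $X$ such that $e(E\otimes L^{-1})\leq C\,\D(E)$.
\end{lemma}

\begin{proof}
Put $\eta=\xi(E)$, so that $e_\eta(E)=\D(E)/2$. By (\ref{energy}) and (\ref{flagenergy}), the stable factors $G_i$ of $E|_S$ satisfy
\[
\sum_i\big(\D(G_i)+r_i|\xi(G_i)-\eta|^2\big)\leq3^{n-2}\,\D(E).
\]
By Theorem \ref{surface}, the factors of rank at least two have total rank at most $C\,\D(E)$. If $c$ is small enough, there are thus at least $r/2$ factors of rank one. The first Chern class $\lambda\in\NS(S)$ of one of them satisfies
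\begin{equation}\label{lambda}
r\,|\lambda-\eta|^2\leq2\cdot3^{n-2}\,\D(E).
\end{equation}
The space $\NS(X)_\R$ is a rational subspace of $\NS(S)_\R$. So the points of the lattice $\NS(S)$ that lie outside it stay at a positive distance from it. For $c$ small, (\ref{lambda}) forces $\lambda\in\NS(X)_\R$. By the Lefschetz theorem, $H^2(X,\Z)\to H^2(S,\Z)$ is injective with torsion free cokernel. Hence $\lambda$ is the restriction of an integral class of type $(1,1)$, say $c_1(L)$. Now $2e(E\otimes L^{-1})=\D(E)+r|\eta-\lambda|^2$, and we conclude with (\ref{lambda}).
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $(X,H)$ be a polarized projective manifold of dimension $n\geq2$ whose fundamental group has finite order $m$. There exists $\delta>0$ such that $\Delta(E)\cdot H^{n-2}\geq\delta\,r^{n/(n-1)}$ for every stable torsion free sheaf $E$ of rank $r>m$.
\end{theorem}

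\begin{proof}
We have to show that $\D(E)\geq\delta\,r^{1/(n-1)}$.

Assume first that $m=1$. We can suppose that $E$ is reflexive, and that $\D(E)\leq c\,r$ with $c$ as in Lemma \ref{twist}, since otherwise there is nothing to prove. Let $L$ be given by that lemma. The sheaf $E\otimes L^{-1}$ and its dual have the same energy, and one of them, say $E'$, has slope at most zero. Being stable of rank at least two, $E'$ has no non zero section. Proposition \ref{sections} applied to $E'$ gives
\[
r\leq C\,\D(E)\,(1+\D(E))^{n-2}.
\]
As $r\geq2$, this shows first that $\D(E)$ is bounded away from zero, and then that $r\leq C\,\D(E)^{n-1}$.

In general, let $\pi:\widetilde X\to X$ be the universal cover, with group $\Gamma$ and polarization $\pi^*H$. The sheaf $\pi^*E$ is semistable. Let $G\subset\pi^*E$ be its first stable factor. The subsheaf $\sum_{\gamma\in\Gamma}\gamma^*G$ has the same slope as $\pi^*E$, and it descends to a subsheaf of $E$. By stability it has rank $r$, so that $r(G)\geq r/m>1$. Now (\ref{energy}) with $\eta=\xi(\pi^*E)$ gives $\D(\pi^*E)\geq\D(G)$. By the first case,
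\[
m\,\D(E)=\D(\pi^*E)\geq\D(G)\geq\delta\,(r/m)^{1/(n-1)}.\qedhere
\]
\end{proof}

\section{Optimality and applications to the Le Potier function}

\subsection{Elementary modifications of flat bundles}

Here $(X,H)$ is an arbitrary polarized manifold of dimension $n\geq2$. We fix a smooth $Z\in|H|$, and for a line bundle $N$ on $Z$ we put $\deg N=c_1(N)\cdot H^{n-2}$.

\begin{lemma}\label{modif}
Let $V$ be a unitary flat bundle of rank $R$ on $X$. Let $\varphi:V\to N$ be a surjection onto a line bundle on $Z$ whose kernel contains no non zero direct summand of $V$. Then there is a stable torsion free sheaf $G$ on $X$ such that
\[
r(G)\geq R/d,\qquad-d\leq c_1(G)\cdot H^{n-1}\leq-1,\qquad\ch_2(G)\cdot H^{n-2}\geq-\deg N-d^2 .
\]
\end{lemma}

\begin{proof}
Let $E=\ker\varphi$. Then $c_1(E)\cdot H^{n-1}=-d$ and $\ch_2(E)\cdot H^{n-2}=d/2-\deg N$.

We claim that every non zero subsheaf $E'\subset E$ has negative degree. The bundle $V$ is polystable of degree zero \cite{Kob}. So if the claim failed for $E'$, the saturation of $E'$ in $V$ would be a direct summand $V'$, equal to $E'$ in codimension one. Then $\varphi|_{V'}$ would vanish at the generic point of $Z$, hence everywhere, which is excluded.

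The degrees of the stable factors $G_i$ of $E$ are therefore negative integers with sum $-d$. In particular there are at most $d$ factors. By the inequalities of Bogomolov and Hodge, $\ch_2(G_i)\cdot H^{n-2}\leq\frac d2r_i\mu(G_i)^2\leq\frac d2$. It suffices to take for $G$ a factor of largest rank.
\end{proof}

\begin{theorem}\label{sharp}
For every $(X,H)$ there exist $C>0$ and stable sheaves $G$ of arbitrarily large rank $r$ such that $\Delta(G)\cdot H^{n-2}\leq C\,r^{n/(n-1)}$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{modif} to the evaluation map $H^0(Z,\cO_Z(k))\otimes\cO_X\to\cO_Z(k)$ for $k\geq1$. We get a stable sheaf $G$ of rank $r\geq c\,k^{n-1}$, with $c>0$ independent of $k$. Since $\deg\cO_Z(k)=kd$, the Hodge inequality gives
\[
\Delta(G)\cdot H^{n-2}=\big(c_1(G)^2-2r\,\ch_2(G)\big)\cdot H^{n-2}\leq d+2r(kd+d^2)\leq C\,r^{n/(n-1)}.\qedhere
\]
\end{proof}

\subsection{The Le Potier function of a surface}

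Let $X$ be a surface. Recall that
\[
\phi(\mu)=\sup\Big\{\frac{\ch_2(E)}{d\,r(E)}\ :\ E\text{ semistable},\ \mu(E)=\mu\Big\}.
\]
Bogomolov's inequality gives $\phi(\mu)\leq\mu^2/2$, and $\phi(0)=0$ because of $\cO_X$.

\begin{theorem}\label{lepotier}
For a polarized surface $(X,H)$, consider the following conditions:
\begin{enumerate}
\item[(a)] $\pi_1(X)$ is finite;
\item[(b)] there is $\delta>0$ such that $\Delta(E)\geq\delta r^2$ for all stable sheaves of sufficiently large rank $r$;
\item[(c)] $\limsup_{\mu\to0,\ \mu\neq0}\phi(\mu)<0$;
\item[(d)] the finite quotients of $\pi_1(X)$ have bounded order.
\end{enumerate}
Then {\rm(a)} $\Rightarrow$ {\rm(b)} $\Rightarrow$ {\rm(c)} $\Rightarrow$ {\rm(d)}. In particular, the Le Potier function is discontinuous at $0$ when $\pi_1(X)$ is finite, and the four conditions are equivalent when $\pi_1(X)$ is residually finite.
\end{theorem}

\begin{proof}
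The first implication is Theorem \ref{main}. Assume (b), and let $E$ be semistable of small slope $\mu\neq0$. Its stable factors $G_i$ have slope $\mu$ and integral degree, so $r_i\geq1/(d|\mu|)$ is large. Hence
\[
\frac{\ch_2(G_i)}{r_i}=\frac{\xi(G_i)^2}2-\frac{\Delta(G_i)}{2r_i^2}\leq\frac{d\mu^2-\delta}2 ,
\]
and (c) follows by additivity of $\ch_2$.

Suppose now that (d) fails. We construct semistable sheaves of non zero slope for which both $\mu$ and $\ch_2/r$ tend to zero, so that (c) fails. There are two cases.

\smallskip
\emph{The finite quotients of $\Gamma=\pi_1(X)$ have irreducible representations of unbounded dimension.} These define stable unitary flat bundles $V$ of unbounded rank \cite{Kob}. Let $g$ be the genus of $Z$ and $M$ a line bundle of degree $g$ on $Z$. As $\chi(Z,V^*\otimes M)>0$, there is a non zero map $V\to M$. Its image is a line bundle $N$ on $Z$ with $\deg N\leq g$. Lemma \ref{modif} provides stable sheaves of unbounded rank, with bounded non zero degree and with $\ch_2\geq-g-d^2$. Together with $\phi(\mu)\leq\mu^2/2$, this gives what we want.

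\smallskip
\emph{These dimensions are bounded.} By Jordan's theorem, there is an integer $J$ such that the image of each of these representations has an abelian subgroup of index at most $J$. Since $\Gamma$ is finitely generated, the intersection $\Gamma'$ of its subgroups of index at most $J$ has finite index. The group $[\Gamma',\Gamma']$ acts trivially in all these representations, so $\Gamma'$ has abelian image in every finite quotient of $\Gamma$. These images have unbounded order. Thus $\Gamma'$ has infinite abelianization, and the corresponding \'etale cover $Y\to X$ has a non constant Albanese map $a:Y\to A$.

Let $\Theta$ be an ample line bundle on $A$ and $\theta=a^*c_1(\Theta)$. Let $Y_k$ be a connected component of the fibre product of $a$ with the multiplication by $k$ on $A$. The second projection $Y_k\to A$ pulls $\Theta$ back to a line bundle $L_k$, whose real Chern class is the pull-back of $k^{-2}\theta$. Let $E_k$ be the direct image of $L_k$ under the \'etale map $Y_k\to X$. On a Galois closure, $E_k$ becomes a direct sum of line bundles of equal degree, so $E_k$ is semistable. If $t$ is the degree of $Y\to X$, then
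\[
\mu(E_k)=\frac{\theta\cdot H|_Y}{t\,d\,k^{2}}>0,\qquad\frac{\ch_2(E_k)}{r(E_k)}=\frac{\theta^2}{2t\,k^{4}},
\]
and both tend to zero.
\end{proof}

\subsection{Sheaves of small slope in higher dimension}

\begin{theorem}\label{linear}
Let $(X,H)$ be a polarized projective manifold of dimension $n\geq2$ with finite fundamental group. There exists $\delta>0$ such that every semistable torsion free sheaf $E$ with $|\mu(E)|\leq\delta$ satisfies
\[
\ch_2(E)\cdot H^{n-2}\leq-\delta\,|c_1(E)\cdot H^{n-1}| .
\]
\end{theorem}

\begin{proof}
By pulling back to the universal cover and taking the double dual, we can assume that $X$ is simply connected and $E$ is reflexive. Let $\mu=\mu(E)$. Proposition \ref{sections} gives
\[
r|\mu|\leq Ce(E)=C\big(d\,r\mu^2-\ch_2(E)\cdot H^{n-2}\big).
\]
If $|\mu|\leq1/(2Cd)$, it follows that $\ch_2(E)\cdot H^{n-2}\leq-r|\mu|/(2C)$.
\end{proof}

\section{Appendix: almost parallel frames}

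We prove here the lemma used in Section 3. It is an $L^2$ and Hilbert-Schmidt version of the fact, due to M.~Gromov \cite{Gr} in his study of the K-area, that a bundle with uniformly small curvature on a simply connected manifold is trivial. The averaging over the centre of the radial gauge is borrowed from the homotopy operator of T.~Iwaniec and A.~Lutoborski \cite{IL}. No smallness assumption is needed.

\begin{lemma}\label{frame}
Let $M$ be a compact simply connected Riemannian manifold. There is a constant $C$ with the following property. For every hermitian bundle $W$ of any rank $R$, with a unitary connection $\nabla$ of curvature $F$, there is a smooth section $U$ of $\Hom(\C^R,W)$ such that $0\leq UU^*\leq\Id$ and
\[
\int_M\Big(|\nabla U|^2+\tr(\Id-UU^*)\Big)dV\leq C\int_M|F|^2dV .
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=\|F\|_{L^2}$. Fix $\rho>0$ such that $5\rho$ is smaller than the convexity radius, and a finite cover of $M$ by balls $B_a=B(x_a,\rho)$. All non empty intersections of the $B_a$ are convex, so the nerve of this cover is homotopy equivalent to $M$. In particular it is simply connected.

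\smallskip
\emph{Local frames.} Identify $B=B(x_a,5\rho)$ with a euclidean ball by normal coordinates. For $p\in B$, let $u_p:\C^R\to W|_B$ be a unitary frame which is parallel along the straight segments issuing from $p$. In this frame the connection form is
\[
A_x(v)=\int_0^1t\,F_{p+t(x-p)}(x-p,v)\,dt .
\]
Hence $|\nabla u_p|^2(x)\leq C\int_0^1|F|^2(p+t(x-p))\,dt$. We integrate over $(p,x)\in B\times B$, and take $p+t(x-p)$ as a new variable, in place of $x$ when $t\geq\frac12$ and in place of $p$ when $t<\frac12$. This gives $\int_B\int_B|\nabla u_p|^2\leq C\varepsilon^2$. A suitable choice of $p$ therefore provides a smooth unitary frame $u_a$ on $B(x_a,5\rho)$ with
\begin{equation}\label{local}
\|\nabla u_a\|_{L^2}\leq C\varepsilon .
\end{equation}

\emph{Transition functions.} If $B_a\cap B_b\neq\emptyset$, the unitary matrix $g_{ab}=u_a^*u_b$ is defined on $B'=B(x_a,3\rho)$, and $|dg_{ab}|\leq|\nabla u_a|+|\nabla u_b|$. The Poincar\'e inequality, applied to each entry, gives
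\[
\int_{B'}\int_{B'}|g_{ab}(x)-g_{ab}(y)|^2\leq C\varepsilon^2 .
\]
So for a suitable $y$, the constant unitary matrix $c_{ab}=g_{ab}(y)$ satisfies
\begin{equation}\label{transition}
\|u_b-u_ac_{ab}\|_{L^2(B_a\cap B_b)}\leq C\varepsilon .
\end{equation}
We can arrange that $c_{ba}=c_{ab}^{-1}$ and $c_{aa}=\Id$. The finitely many non empty triple intersections have positive volume. Hence (\ref{transition}) implies $|c_{ab}c_{bb'}-c_{ab'}|\leq C\varepsilon$ whenever $\{a,b,b'\}$ is a simplex of the nerve.

\smallskip
\emph{Trivialization.} Fix edge paths $\gamma_a$ in the nerve from a base vertex to each vertex $a$. Let $c_a$ be the ordered product of the matrices attached to the edges of $\gamma_a$. For each edge $(a,b)$, the path $\gamma_a$ followed by $(a,b)$ can be turned into $\gamma_b$ by finitely many moves, each of which inserts or deletes a backtrack, or crosses a triangle. These moves are chosen once and for all, independently of $W$. The Hilbert-Schmidt norm is invariant under left and right multiplication by unitary matrices, so each move changes the product by at most $C\varepsilon$. Thus $|c_ac_{ab}-c_b|\leq C\varepsilon$. After replacing $u_a$ by $u_ac_a^{-1}$, we still have (\ref{local}), and now
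\begin{equation}\label{overlap}
\|u_a-u_b\|_{L^2(B_a\cap B_b)}\leq C\varepsilon .
\end{equation}

\emph{Gluing.} Let $(\chi_a)$ be a fixed partition of unity subordinate to $(B_a)$, and set $U=\sum_a\chi_au_a$. On $B_b$ we have
\[
\nabla U=\sum_a\chi_a\nabla u_a+\sum_ad\chi_a\otimes(u_a-u_b),
\]
and on all of $M$,
\[
\Id-UU^*=\frac12\sum_{a,b}\chi_a\chi_b\,(u_a-u_b)(u_a-u_b)^*\geq0 .
\]
The lemma follows from (\ref{local}) and (\ref{overlap}).
\end{proof}

\end{document}
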